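\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\hs}{\tfrac\theta2}

\begin{document}

\title[Uniqueness of bounded solutions]{Unconditional uniqueness of bounded solutions to the non-cutoff Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the non-cutoff Boltzmann equation on the torus is locally well posed for bounded measurable data with polynomial decay and no vacuum, for all $-3<\gamma\le1$ and $0<s<1$. The data need not be small or continuous. Uniqueness holds among all bounded non-negative distributional solutions with sufficient polynomial decay. In particular, the global solutions of Alonso, Morimoto, Sun and Yang are unique. The solution depends continuously on the datum in the weak topology, and as a consequence the smallness in $L^2\cap L^\infty$ required in their theorem can be replaced by smallness in $H^{-1}$. The proof combines a De Giorgi estimate, a maximal regularity bound for an adjoint problem and velocity averaging.

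{\bf keywords:} Boltzmann equation, uniqueness, rough data, duality, velocity averaging.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setup and Objective}
This paper concerns the Cauchy problem
\begin{equation}\label{BE}
\cT F=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad \cT=\partial_t+v\cdot\nabla_x,
\end{equation}
where $x\in\T^3=\R^3/\mathbb Z^3$, $v\in\R^3$ and
\[
Q(f,g)=\iint_{\R^3\times\mathbb S^2}B\,(f_*'g'-f_*g)\dd\sigma\dd v_*,\qquad
v',\,v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\,\sigma .
\]
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. The kernel $B=|v-v_*|^\gamma b(\cos\theta)$ is supported in $\theta\le\pi/2$, where
\begin{equation}\label{kernel}
C_b^{-1}\theta^{-2-2s}\le b(\cos\theta)\le C_b\,\theta^{-2-2s},\qquad -3<\gamma\le1,\quad 0<s<1 .
\end{equation}
No regularity of $b$ is assumed. The space $L^p_q$ has norm $\|\jp v^qf\|_{L^p}$, and $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

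In weak form, $\jp{Q(f,g),\vp}=\int g\,A_f\vp\dd v$ with $A_f\vp=\iint Bf_*(\vp'-\vp)\dd\sigma\dd v_*$. Given a large $q$, a \emph{weak solution} is a non-negative $F\in L^\infty(0,T;L^\infty_q)$ such that
\[
\iiint F\,(\cT\vp+A_F\vp)\dd v\dd x\dd t+\iint F_0\,\vp(0)\dd v\dd x=0
\qquad\text{for all }\vp\in C_c^\infty([0,T)\times\T^3\times\R^3).
\]
We always take the representative that is weak-$*$ continuous in time. A weak solution is called \emph{regular} if in addition
\begin{equation}\label{regular}
F\in L^2((0,T)\times\T^3;H^s_{\rm loc}(\R^3))\qquad\text{and}\qquad \int F\dd v\ge D_0>0\quad\text{for a.e. }(t,x).
\end{equation}
For $M>0$ and $0<\delta\le1/4$, let $\cK_q(M,\delta)$ be the set of measurable data such that
\[
0\le F_0\le M\jp v^{-q},\qquad
\text{for each $x_0$ there is $v_0$ with $F_0\ge\delta$ a.e.\ on $B_\delta(x_0)\times B_\delta(v_0)$.}
\]
The second condition, taken from \cite{HST}, excludes vacuum. Every small perturbation of $\mu$ satisfies it. Our objective is to show that such data determine the solution.

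\subsection{Significance and Main Results}
Global solutions from merely bounded data were first constructed by Alonso, Morimoto, Sun and Yang. We say that $F_0$ is \emph{normalized} if it has the same total mass, momentum and energy as $\mu$.

\begin{thmA}[\cite{AMSY}]
Let $\gamma,s\in(0,1)$. For each large $k_0$ there is $k_1>k_0$, and for each small $\delta_0>0$ there is $\delta_*>0$, with the following property. If $0\le F_0\in L^2_{k_1}$ is normalized and $\|F_0-\mu\|_{L^2_{k_0}\cap L^\infty_{k_0}}\le\delta_*$, then \eqref{BE} has a global weak solution with $\|F(t)-\mu\|_{L^\infty_{k_0}}\le\min\{\delta_0,Ce^{-\lambda t}\}$ for some $C,\lambda>0$.
\end{thmA}

Uniqueness was left open in \cite{AMSY}. Existence has since been extended to other potentials \cite{SS,Cao}, and to large bounded data for short times when $\gamma<0$ \cite{HST}. For hard potentials and large regular data with polynomial decay, see \cite{LLX}.

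The uniqueness theorems known to us for rough data concern soft potentials, and each has an additional hypothesis. Henderson, Snelson and Tarfulea \cite{HST} require the datum to be H\"older continuous and free of vacuum. Deng and Sakamoto \cite{DS} work with Gaussian tails and require one of the solutions to have logarithmic regularity in $L^\infty_x$. Chen, Nguyen and Yang \cite{CNY} treat $\gamma+2s\le0$ and small data in a critical norm, with uniqueness in a ball of a norm that contains smoothing estimates. For Landau-type equations, see Alonso, Gualdani and Sun \cite{AGS}, and Wang \cite{Wang}, who treats uniformly continuous solutions. Our first theorem needs no continuity and no smallness, and it includes hard potentials.

\begin{thm}[Local well-posedness]\label{main}
Assume \eqref{kernel}. There is $q_0=q_0(\gamma,s,C_b)$ such that the following holds.

\noindent(a) Let $F,G\in L^\infty(0,T;L^\infty_{q_0})$ be weak solutions with the same datum. If $G$ is regular, then $F=G$.

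\noindent(b) Let $q\ge q_0$. There is $T=T(M,\delta,q)>0$ such that every $F_0\in\cK_q(M,\delta)$ generates a regular solution $F\le2M\jp v^{-q}$ on $[0,T]$. For each $T'\le T$, it is the only weak solution in $L^\infty(0,T';L^\infty_{q_0})$ with datum $F_0$.

\noindent(c) If $F_0^n,F_0\in\cK_q(M,\delta)$ and $F_0^n\to F_0$ in the sense of distributions, then the solutions satisfy
\[
\sup_{t_0\le t\le T}\|F^n(t)-F(t)\|_{L^\infty_{q'}}\to0\qquad\text{for all }t_0>0,\ q'<q .
\]
\end{thm}

The competing solution $F$ in (a) is not assumed to have any regularity, lower bound or energy inequality. The second theorem strengthens Theorem A in two ways.

\begin{thm}[Global well-posedness]\label{global}
Suppose that the kernel satisfies \eqref{kernel} and the assumptions of \cite{AMSY}; in particular $\gamma,s\in(0,1)$. In Theorem A take $k_0\ge q_0$ and $\delta_0$ small.

\noindent(a) The solution in Theorem A is the only weak solution in $L^\infty_{\rm loc}([0,\infty);L^\infty_{q_0})$ with its datum.

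\noindent(b) For all $M,\delta$ there is $\ve>0$ such that every normalized $F_0\in\cK_{k_1+2}(M,\delta)$ with
\[
\|F_0-\mu\|_{H^{-1}(\T^3\times\R^3)}\le\ve
\]
generates a global weak solution. It is unique in the same class, and $\|F(t)-\mu\|_{L^\infty_{k_0}}\le Ce^{-\lambda t}$ for some $C,\lambda>0$.
\end{thm}

For example, (b) applies to $F_0=\rho(nx)\mu(v)$ with $n$ a large integer, where $\rho$ is any measurable function on $\T^3$ with mean one that is bounded above and away from zero. These data need not be close to $\mu$ in any $L^p$ norm or in relative entropy. For large-amplitude solutions under angular cutoff, see \cite{DHWY}.

\begin{rmk}
One would like to have uniqueness for \emph{every} non-negative $F_0\in L^\infty_{q_0}$. We do not prove this: the lower bound in \eqref{regular} supplies all the ellipticity that we use, and the case of rough data with vacuum remains open. We also obtain no rate in Theorem~\ref{main}(c), and we have not optimized $q_0$.
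\end{rmk}

\subsection{Notations}
We write $\|f\|_{H^\alpha_l}=\|\jp v^lf\|_{H^\alpha_v}$, $\Delta_hg=g(v+h)-g(v)$ and $\hat u=u/|u|$. The Fourier variables of $x$ and $v$ are $\xi$ and $\eta$. Norms of functions of $(x,v)$ include the $L^2_x$ norm, except that $L^\infty_q$ includes the supremum in $x$. Implicit constants may depend on $\gamma,s,C_b$, on the weights and on the bounds named in each statement. They never depend on the truncation parameter $n$ or on the length of a time interval.

\subsection{Methodology and organization}
The difference $w=F-G$ solves $\cT w=Q(G,w)+Q(w,F)$. Since $F$ is only bounded, the last term lies in $L^2_{t,x}H^{-2s}_v$. To estimate $w$ in $L^2$ we therefore need $2s$ velocity derivatives of the solution of an adjoint problem with coefficient $G$.

Although $G$ is discontinuous at $t=0$, the De Giorgi estimate of Imbert and Silvestre \cite{IS} makes it uniformly continuous at time $t$ on the scales $t^{1+1/(2s)}$ in $x$ and $t^{1/(2s)}$ in $v$. We freeze the coefficient on these scales. The resulting bound is critical as $t\to0$ and has a large constant, so it does not by itself give uniqueness. The missing smallness comes from the position of $w$ in $Q(w,F)$. This term sees $w$ only through a negative Sobolev norm in $v$, and on $(0,\tau)$ velocity averaging makes that norm smaller than the $L^2$ norm by a power of $\tau$.

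Several ingredients have precedents. Negative Sobolev norms and hypoellipticity are used for uniqueness in \cite{AGS,DS}. Duality with an $L^2$ bound for the top-order velocity derivatives is the method of \cite{Wang}. The anisotropic symbol in Section~\ref{sec:adj} is that of \cite{AHL}, and the weighted estimate in Section~\ref{sec:apriori} follows \cite{AMSY0}. The barrier estimate in the existence proof is due to Golding, Henderson and Silvestre \cite{GHS}, after \cite{IMS}; we prove the version that we need for truncated kernels. Deducing global existence from a short-time theorem is in the spirit of \cite{SS}.

Section~\ref{sec:tools} collects the tools. Sections~\ref{sec:apriori} and~\ref{sec:adj} contain the linear theory. Theorem~\ref{main} is proved in Section~\ref{sec:local} and Theorem~\ref{global} in Section~\ref{sec:global}.

\section{Technical Toolbox}\label{sec:tools}

\subsection{The collision operator and Fourier multipliers}
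Put $u=v-v_*$, $h=v'-v$ and $r=|h|=|u|\sin\hs$. With $e$ on the unit circle of $u^\perp$,
\begin{equation}\label{jump}
h=-u\sin^2\hs+r\cos\hs\;e,\qquad B\dd\sigma=j\dd r\dd e,\qquad j\approx|u|^{\gamma+2s}r^{-1-2s}\one_{r\le|u|/\sqrt2}.
\end{equation}
Singular integrals in $\sigma$ are computed by integrating in $e$ first. For an interval $I$, a superscript $I$ means that $B$ is replaced by $B\one_{r\in I}$. We abbreviate $\flat=(0,1]$ and $\sharp=(1,\infty)$.

For fixed $u$, the operator $P_u^I\vp=\int B^I\Delta_h\vp\dd\sigma$ commutes with translations, and
\begin{equation}\label{super}
A^I_f\vp(v)=\int f(v-u)\,P^I_u\vp(v)\dd u .
\end{equation}
The symbol of $P_u^I$ is $-\Psi^I(u,\eta)$, where
\[
\Psi^I(u,\eta)=\int B^I(1-E)\dd\sigma,\qquad E=e^{-i\sin^2(\theta/2)\,u\cdot\eta}\,J_0\big(\tfrac12|u\wedge\eta|\sin\theta\big),
\]
and $J_0$ is the Bessel function. Since $\min(1,z^2)\lesssim1-|J_0(z)|$ and $|1-J_0(z)|\lesssim\min(1,z^2)$,
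\begin{equation}\label{E}
|1-E|\lesssim\min\big(1,\ r^2|\hat u\wedge\eta|^2+r^2|\eta|/|u|\big),\qquad
\operatorname{Re}(1-E)\gtrsim\min\big(1,\ r^2|\hat u\wedge\eta|^2\big).
\end{equation}
Integration in $r$ gives, uniformly in $I$,
\begin{equation}\label{Psi}
|\Psi^I(u,\eta)|\lesssim|u|^\gamma\jp{|u||\eta|}^{2s}\lesssim|u|^\gamma\jp u^{2s}\jp\eta^{2s}.
\end{equation}
Similarly, if $0<\ell\le1$ and $|\nabla^i\chi|\lesssim\ell^{-i}$ for $i\le2$, then $|\int\Delta_h\chi\dd e|\lesssim\min(1,r^2/\ell^2+r^2/|u|^2)$. Hence
\begin{equation}\label{Pchi}
|P^I_u\chi|\lesssim\ell^{-2s}|u|^\gamma\jp u^{2s}.
\end{equation}

\begin{lem}\label{lem:Q}
Let $\kappa=\frac12\min(s,\gamma+3)$, $l\ge0$ and $0<\ve\le1$. Then
\begin{align}
\|Q^I(f,g)\|_{H^{-2s}}&\lesssim\min\big\{\|f\|_{L^\infty_6}\|g\|_{L^2_6},\ \|f\|_{L^2_6}\|g\|_{L^\infty_6}\big\},\label{Q1}\\
\|A^\flat_f\vp\|_{L^2_{-l-6}}&\lesssim\|f\|_{L^\infty_6}\|\vp\|_{H^{2s}_{-l}},\label{Q2}\\
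|\jp{Q^\flat(w,F),\vp}|&\lesssim\|F\|_{L^\infty_{l+6}}\|\vp\|_{H^{2s}_{-l}}\Big(\ve^\kappa\|w\|_{L^2_{12}}+\ve^{-1/2}\|w\|_{H^{-1}}^{1/2}\|w\|_{L^2_{12}}^{1/2}\Big).\label{Q3}
\end{align}
\end{lem}

\begin{proof}
We have $\jp{v-u}^{-6}\jp v^{-6}\lesssim\jp u^{-6}$, and $|u|^\gamma\jp u^{2s-6}$ is integrable. Thus \eqref{Q1} follows from \eqref{super}, \eqref{Psi} and Plancherel's theorem. The kernel of $P^\flat_u$ is supported in $|h|\le1$. By a partition of unity into unit balls, its $H^{2s}\to L^2$ bound is therefore also a bound from $H^{2s}_{-l}$ to $L^2_{-l}$. This gives \eqref{Q2}, and also
\begin{equation}\label{Q4}
|\jp{Q^\flat(w,F),\vp}|\lesssim\|F\|_{L^\infty_{l+6}}\|\vp\|_{H^{2s}_{-l}}\|w\|_{L^2_6}.
\end{equation}
To improve \eqref{Q4} we show that, for $|z|\le1$,
\begin{equation}\label{PsiH}
\int\jp u^{-6}\sup_\eta\,\jp\eta^{-2s}\big|\Psi^\flat(u+z,\eta)-\Psi^\flat(u,\eta)\big|\dd u\lesssim|z|^\kappa .
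\end{equation}
By \eqref{Psi}, the region $|u|\le2|z|$ contributes $O(|z|^{\gamma+3})$. Elsewhere put $\epsilon=|z|/|u|\le\frac12$ and $Y=\jp{|u||\eta|}$, and write
\[
\Psi^\flat=2\pi|u|^\gamma\int_{|u|\sin(\theta/2)\le1}b\,(1-E)\sin\theta\dd\theta .
\]
The change in $|u|^\gamma$ costs $O(\epsilon|u|^\gamma Y^{2s})$, and the change in the range of $\theta$ costs $O(\epsilon|u|^{\gamma+2s})$. Since $|J_0'(z)|\lesssim\min(1,|z|)$, the change in $E$ is $O(\min(1,\epsilon\theta Y,\epsilon\theta^2Y^2))$. We bound this by $\epsilon\theta^2Y^2$ for $\theta\le1/Y$ and by $(\epsilon\theta Y)^s$ for $\theta>1/Y$, which costs $O(\epsilon^s|u|^\gamma Y^{2s})$. As $\epsilon^s\le\epsilon^\kappa$ and $\gamma-\kappa>-3$, \eqref{PsiH} follows.

Let $w_\ve$ be a mollification of $w$ in $v$ with kernel supported in $B_\ve$. It makes $w-w_\ve$ an average of the differences $w-w(\cdot-z)$ with $|z|\le\ve$, and
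\[
A^\flat_{w-w(\cdot-z)}\vp(v)=\int w(v-u)\,(P^\flat_u-P^\flat_{u-z})\vp(v)\dd u .
\]
By \eqref{PsiH}, the bound \eqref{Q4} holds for $Q^\flat(w-w_\ve,F)$ with an extra factor $\ve^\kappa$. For $Q^\flat(w_\ve,F)$ use \eqref{Q4} and $\|w_\ve\|^2_{L^2_6}\le\|w_\ve\|_{L^2}\|w_\ve\|_{L^2_{12}}\lesssim\ve^{-1}\|w\|_{H^{-1}}\|w\|_{L^2_{12}}$.
\end{proof}

\subsection{The Carleman representation}
We recall the following standard formulas \cite{ADVW,Sil}. The kernel
\[
K_f(v,h)=\int_{y\perp h}f(v+y)\,\frac{4B}{|h||u|}\dd y,\qquad |u|^2=|h|^2+|y|^2,\quad\tan\hs=\frac{|h|}{|y|},
\]
is even in $h$, and $4B/(|h||u|)\approx|h|^{-3-2s}|y|^{\gamma+2s+1}\one_{|y|\ge|h|}$. With principal values understood,
\begin{gather*}
Q^I(f,g)=L^I_fg+(f*S^I)\,g,\qquad L^I_fg=\int_{|h|\in I}K_f(v,h)\Delta_hg\dd h,\qquad
A^I_f\vp=\int_{|h|\in I}K_f(v+h,h)\Delta_h\vp\dd h,\\
f*S^I=\int_{|h|\in I}\big(K_f(v,h)-K_f(v+h,h)\big)\dd h,\\
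S^I(u)=|u|^\gamma\int b\,\Big(\cos^{-3-\gamma}\hs\;\one_I\big(|u|\tan\hs\big)-\one_I\big(|u|\sin\hs\big)\Big)\dd\sigma .
\end{gather*}
Exchanging the integrations in $h$ and $y$ gives, with $h=|y|\tan\hs\;e$ and $e\perp y$,
\begin{equation}\label{Ly}
L^I_fg(v)=\int f(v+y)\iint\Big(\frac{|y|}{\cos\hs}\Big)^{\gamma}\,\frac{b\,\sin\theta}{\cos^3\hs}\,\one_I(|h|)\,\Delta_hg(v)\dd e\dd\theta\dd y .
\end{equation}
Since $-2<\gamma+2s+1<4$, we have the pointwise bound
\begin{equation}\label{Kpt}
|K_f(v,h)|\lesssim\|f\|_{L^\infty_6}\jp v^4|h|^{-3-2s}.
\end{equation}
In $S^I$, an endpoint $\rho$ of $I$ separates the two indicator functions only if $\rho\le|u|$, and then only for an interval of angles $\theta\approx\rho/|u|$ of length $O(\theta^3)$. Therefore
\begin{equation}\label{S}
S^{(0,\infty)}=c_0|u|^\gamma,\quad c_0=\int b\,\big(\cos^{-3-\gamma}\hs-1\big)\dd\sigma;\qquad
|S^I|\lesssim|u|^\gamma\jp u^{2s-2}\quad\text{if }I\subset(0,1].
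\end{equation}

Let $m=m(v)$ be a smooth weight. The identities
\begin{align*}
2g(m'g'-mg)&=-m'(g'-g)^2+(m'g'^2-mg^2)+g^2(m'-m),\\
2\vp(\vp'-\vp)&=-(\vp'-\vp)^2+\vp'^2-\vp^2
\end{align*}
give
\begin{align}
2\jp{Q^I(f,g),mg}&=-\iint_{|h|\in I}K_f(v,h)\,m(v)|\Delta_hg|^2+\int g^2\big(m\,f*S^I+A^I_fm\big),\label{id1}\\
2\jp{A^I_f\vp,m\vp}&=-\iint_{|h|\in I}K_f(v,h)\,m(v+h)|\Delta_h\vp|^2+\int\vp^2\,Q^I(f,m).\label{id2}
\end{align}

We use the coercivity theorem of Chaker and Silvestre \cite{CS}: if a kernel $K\ge0$ satisfies
\[
\big|\{z\in\mathcal B:K(v,z-v)\ge\lambda|z-v|^{-3-2s}\}\big|\ge c|\mathcal B|
\]
for every ball $\mathcal B\subset\R^3$ and every $v\in\mathcal B$, then $\iint K|\Delta_hg|^2\gtrsim_{c}\lambda\|g\|^2_{\dot H^s}$ for all $g$.

\begin{lem}\label{lem:coer}
Let $0\le f\le M\jp v^{-6}$, $\int f\ge D_0$, $R\ge1$ and $\chi\in C_c^\infty(\R^3)$. Constants may depend on $M,D_0,R,\chi$.

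\noindent(a) There are $r_0\in(0,1]$ and $c>0$ such that, for each $|v|\le R$, we have $K_f(v,h)\ge c|h|^{-3-2s}$ whenever $|h|\le r_0$ and $\hat h$ lies in a certain symmetric subset of $\mathbb S^2$ of measure at least $c$.

\noindent(b) If $g$ is supported in $B_R$, then $\|g\|_{H^s}^2\lesssim\iint_{|h|\le1}K_f|\Delta_hg|^2+\|g\|^2_{L^2}$. For general $g$,
\[
\|\chi g\|^2_{H^s}\lesssim\iint_{|h|\le1}K_f(v,h)\min\{\chi(v)^2,\chi(v+h)^2\}|\Delta_hg|^2+\|g\|^2_{L^2(\operatorname{supp}\chi+B_1)}.
\]
(c) The operators $\chi Q^\flat(f,\chi\,\cdot)$ and $\chi A^\flat_f(\chi\,\cdot)$ are bounded from $H^s$ to $H^{-s}$.
\end{lem}

\begin{proof}
(a) The even function $\Omega(\omega)=\int_{y\perp\omega,\,|y|\ge r_0}f(v+y)|y|^{\gamma+2s+1}\dd y$ is bounded on $\mathbb S^2$. Its integral is $2\pi\int_{|y|\ge r_0}f(v+y)|y|^{\gamma+2s}\dd y$, which is bounded below if $r_0$ is small. Hence $\Omega\gtrsim1$ on a set of measure $\gtrsim1$.

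(b) Apply (a) with $R+1$. Outside $\{|v|\le R+1,\ |h|\le r_0\}$, replace $K_f$ by $|h|^{-3-2s}$; this adds at most $C\|g\|_{L^2}^2$ to the quadratic form. A symmetric cone with vertex $v$ and solid angle at least $c$ fills a fixed proportion of every ball containing $v$, so \cite{CS} gives the first bound. The second follows from the first, the product rule for $\Delta_h(\chi g)$ and \eqref{Kpt}.

(c) The inner integral in \eqref{Ly} is a Fourier multiplier with symbol $O(|y|^{\gamma+2s}|\eta|^{2s})$, so $\chi Q^\flat(f,\chi\,\cdot)$ maps $H^{2s}$ to $L^2$. By \eqref{Q1} it maps $L^2$ to $H^{-2s}$. Now interpolate and take adjoints.
\end{proof}

\begin{lem}\label{lem:far}
For $l\ge0$,
\[
\iiint B^\sharp|f_*||g|\,(|\vp|+|\vp'|)\dd\sigma\dd v_*\dd v\lesssim\|f\|_{L^1_{l+3}}\|g\|_{L^2_{l+3}}\|\vp\|_{L^2_{-l}}.
\]
\end{lem}

\begin{proof}
We have $\int B^\sharp\dd\sigma\lesssim\jp u^3$ and $\jp u+\jp{v'}\lesssim\jp v\jp{v_*}$. This settles the term with $\vp$. Let $U=\jp v^{-l}\vp$. For fixed $v_*$, the regular change of variables $v\mapsto v'$ of \cite{ADVW} gives $\iint B^\sharp\jp u^{-3}U'^2\dd\sigma\dd v\lesssim\|U\|_{L^2}^2$. The term with $\vp'$ follows by the Cauchy--Schwarz inequality in $(\sigma,v)$.
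\end{proof}

\subsection{Three kinetic lemmas}
These are elementary variants of known hypoelliptic and averaging estimates; compare \cite{Bou}. After Fourier transform in $(x,v)$, the operator $\cT$ becomes differentiation along the lines $\eta(t)=\eta_0-t\xi$.

\begin{lem}[Averaging on a short interval]\label{lem:avg}
Let $0<\tau\le1$ and $w\in L^2((0,\tau)\times\T^3\times\R^3)$. If $\cT w=S$ and $w(0)=0$, then
\[
\|w\|_{L^2(0,\tau;H^{-1})}\lesssim\tau^{1/16}\big(\|w\|_{L^2(0,\tau;L^2)}+\|S\|_{L^2(0,\tau;H^{-2s})}\big).
\]
\end{lem}

\begin{proof}
Along a line put $V(t)=\hat w(t,\xi,\eta(t))$ and $\Sigma(t)=\jp{\eta(t)}^{-2s}\hat S(t,\xi,\eta(t))$, both extended by zero for $t<0$. Let $N=\tau^{-1/8}$. If $|\eta(t)|\le N$ and $0<t-t'<N^2/|\xi|$, then $|\eta|\le2N^2$ on $(t',t)$, so
\[
|V(t)|\le|V(t')|+CN^{4s}\tau^{1/2}\|\Sigma\|_{L^2}.
\]
Averaging in $t'$ gives $|V(t)|^2\lesssim|\xi|N^{-2}\|V\|^2_{L^2}+\tau N^{8s}\|\Sigma\|^2_{L^2}$. This also holds for $\xi=0$. The set of $t\in(0,\tau)$ with $|\eta(t)|\le N$ has measure at most $\min(\tau,2N/|\xi|)$. Hence
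\[
\int_0^\tau\jp{\eta(t)}^{-2}|V|^2\dd t\lesssim(N^{-1}+N^{-2})\|V\|^2_{L^2}+\tau^2N^{8s}\|\Sigma\|^2_{L^2}.
\]
Integrate in $\eta_0$ and sum over $\xi$.
\end{proof}

\begin{lem}[Maximal regularity]\label{lem:max}
Let $|\cdot|_*$ be any norm on $\R^3$ and let $a(\eta)=c\,(1+\min(n,|\eta|_*))^{2s}$ with $c,n>0$. Let $p(t,\eta)$ be bounded and measurable, with $\operatorname{Re}p\ge a$. If $U\in L^2((t_1,t_2)\times\T^3\times\R^3)$ solves $-\cT U+p(t,D_v)U=g$ with $U(t_2)=0$, then $\|a(D_v)U\|_{L^2}\le6\|g\|_{L^2}$.
\end{lem}

\begin{proof}
Along a line write $a(t)=a(\eta(t))$. Duhamel's formula gives
\[
a(t)|\hat U(t)|\le\int_t^{t_2}\mathsf k(t,t')|\hat g(t')|\dd t',\qquad\mathsf k(t,t')=a(t)\exp\Big(-\int_t^{t'}a\Big),\quad t<t'.
\]
Clearly $\int\mathsf k\dd t\le1$. We have $|\eta|_*\ge\frac12|\eta(t)|_*$ on the first eighth of $(t,t')$ if $|\eta(t')-\eta(t)|_*\le4|\eta(t)|_*$, and on the last five eighths otherwise. Thus $\int_t^{t'}a\ge(t'-t)a(t)/32$, and $\int\mathsf k\dd t'\le32$. Schur's test concludes the proof.
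\end{proof}

\begin{lem}\label{lem:LM}
Let $U\in L^2((t_1,t_2)\times\T^3;H^s)$ have bounded support in $v$, and let $\cT U\in L^2((t_1,t_2)\times\T^3;H^{-s})$. Then $U\in C([t_1,t_2];L^2)$ and $\frac{\rm d}{{\rm d}t}\|U\|^2_{L^2}=2\jp{\cT U,U}$.
\end{lem}

\begin{proof}
Mollification in $x$ commutes with $\cT$, and for the mollified functions this is the Lions--Magenes lemma. The identity, applied to their differences, shows that they converge in $C([t_1,t_2];L^2)$.
\end{proof}

\section{Linear Local Theory: A priori Estimates}\label{sec:apriori}

In this section and the next, $T\le1$, and $F$, $G$ are weak solutions on $[0,T]$ bounded by $M\jp v^{-q_0}$. We assume that $G$ is regular with constant $D_0$. Implicit constants depend on $M$ and $D_0$. The integer $k\ge12$ is fixed in Proposition~\ref{prop:weight}, and $q_0\ge2k+10$.

\subsection{Scale-invariant continuity of the coefficient}
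We quote the following theorem.

\begin{thmB}[{\cite[Theorem 1.5]{IS}}]
Let $Lg=\int K(v,h)\Delta_hg\dd h$, where $K\ge0$ also depends measurably on $(t,x)$. Suppose that for each $(t,x)$:
\begin{enumerate}
\item[(i)] $\lambda\|g\|^2_{\dot H^s}\le-\jp{Lg,g}+\Lambda\|g\|^2_{L^2}$ for $g$ supported in $B_2$;
\item[(ii)] $\int_{|h|>r}K(v,h)\dd h$ and $\int_{B_2\setminus B_r(v)}K(z,v-z)\dd z$ are at most $\Lambda r^{-2s}$ for $v\in B_2$ and $r>0$;
\item[(iii)] $|\int_{|h|<1/4}(K(v,h)-K(v+h,-h))\dd h|\le\Lambda$ for $v\in B_{7/4}$;
\item[(iv)] if $s\ge\frac12$, then $|\int_{|h|<r}h\,(K(v,h)-K(v+h,-h))\dd h|\le\Lambda(1+r^{1-2s})$ for $v\in B_{7/4}$ and $r\le\frac14$;
\item[(v)] if $s<\frac12$, then $\int_{|h|<r}(h\cdot e)_+^2K(v,h)\dd h\ge\lambda r^{2-2s}$ for $v\in B_2$, $|e|=1$ and $r>0$.
\end{enumerate}
Let $g$ be bounded on $(-1,0]\times B_1\times\R^3$ and a weak solution, in the energy class, of $\cT g=Lg+S$ in $(-1,0]\times B_1\times B_1$. Then
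\[
\|g\|_{C^\alpha((-1/2,0]\times B_{1/2}\times B_{1/2})}\le C(\|g\|_{L^\infty}+\|S\|_{L^\infty}),
\]
where $\alpha>0$ and $C$ depend only on $s,\lambda,\Lambda$.
\end{thmB}

\begin{prop}\label{prop:mod}
On each compact subset of $(0,T]\times\T^3\times\R^3$, the function $G$ is H\"older continuous, with bounds depending only on the set, $M$ and $D_0$. Moreover, there is a non-decreasing function $\omega$ with $\omega(0+)=0$, depending only on $M$ and $D_0$, such that for $|h|\le1$
\begin{equation}\label{mod}
\jp v^6\,|G(t,x+y,v+h)-G(t,x,v)|\le\omega\big(|y|\,t^{-1-\frac1{2s}}+|h|\,t^{-\frac1{2s}}\big).
\end{equation}
\end{prop}

\begin{proof}
Let $K=K_G\one_{|h|\le1}+|h|^{-3-2s}\one_{|h|>1}$. By \eqref{Kpt} and \eqref{S}, we have $\cT G=LG+S$ with $S$ bounded on bounded sets of velocities. By \eqref{regular} and Lemmas~\ref{lem:coer}(c) and~\ref{lem:LM}, $G$ belongs to the energy class: locally in $v$, we have $G\in C_tL^2\cap L^2_{t,x}H^s$ and $\cT G\in L^2_{t,x}H^{-s}$.

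Fix $(t_0,x_0,v_0)$ with $|v_0|\le R$, put $\varrho=t_0^{1/(2s)}\le1$, and consider
\[
g(t,x,v)=G\big(t_0+\varrho^{2s}t,\ x_0+\varrho^{2s}tv_0+\varrho^{1+2s}x,\ v_0+\varrho v\big).
\]
It solves an equation of the same form, with kernel $\varrho^{3+2s}K(v_0+\varrho v,\varrho h)$ and source $\varrho^{2s}S$. Conditions (i)--(v) hold with constants depending only on $R,M,D_0$:
\begin{itemize}
\item (i) follows from \eqref{id1} with $m=1$, \eqref{S} and Lemma~\ref{lem:coer}(b).
\item (ii) follows from \eqref{Kpt}.
\item The integral in (iii) equals $\varrho^{2s}G*S^{(0,\varrho/4)}$, which is bounded by \eqref{S}.
\item By evenness and \eqref{jump}, the integral in (iv) has modulus $\varrho^{2s-1}|\iint B^{(0,\varrho r)}G_*\,u\sin^2\hs\dd\sigma\dd v_*|\lesssim1$.
\item (v) follows from Lemma~\ref{lem:coer}(a) and the definition of $K$ for $|h|>1$.
\end{itemize}
Theorem B gives the first claim. For $|v|\le R$ it also bounds the left side of \eqref{mod} by $C_R$ times a positive power of the argument of $\omega$. For $|v|>R$ the left side is $O(R^{6-q_0})$. Taking the infimum over $R$ defines $\omega$.
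\end{proof}

\subsection{A weighted $L^2$-estimate}
Let $w=F-G$ and $H=\frac12(F+G)$. By bilinearity,
\begin{equation}\label{weq}
\cT w=\cL w+Q^\flat(w,F),\qquad\cL=Q^\flat(G,\cdot)+\cL^\sharp,\qquad\cL^\sharp=Q^\sharp(H,\cdot)+Q^\sharp(\cdot,H).
\end{equation}
Large jumps are treated symmetrically so that the weight $k$ below does not depend on the solutions. By Lemma~\ref{lem:far}, $\cL^\sharp$ is bounded from $L^2_{k+5}$ to $L^2_k$. Define
\[
\cL_n=Q^{[1/n,1]}(G,\cdot)+\cL^\sharp,\qquad\lambda_k=\int b\,\big(1-\cos^{2k}\hs\big)\dd\sigma .
\]
Note that $\lambda_k\to\infty$ as $k\to\infty$, because $b$ is not integrable.

\begin{prop}\label{prop:weight}
There is an integer $k=k(\gamma,s,C_b)\ge12$ such that $\jp{\cL_ng,\jp v^{2k}g}\le C\|g\|^2_{L^2_k}$ for all $g\in C_c^\infty(\R^3)$, uniformly in $(t,x)$ and $n$.
\end{prop}

\begin{proof}
Put $m=\jp v^{2k}$ and $U=\jp v^k|g|$. Since $u\cdot h=-r^2$,
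\[
\frac{\jp{v'}^2}{\jp v^2}=\cos^2\hs+Z,\qquad Z=\Big(1-\frac{|u|^2}{\jp v^2}\Big)\sin^2\hs+\frac{2v_*\cdot h}{\jp v^2}.
\]
By \eqref{jump}, $|Z|\lesssim\theta\jp{v_*}^2/\jp v$ and $|\int Z\dd e|\lesssim\theta^2\jp{v_*}^2/\jp v$. The binomial formula gives
\[
\Big|\int\Big(\frac{m'}m-\cos^{2k}\hs\Big)\dd e\Big|\lesssim\theta^2\jp{v_*}^{2k}/\jp v .
\]
As $\gamma\le1$ and $q_0>2k+4$, it follows for $f\in\{G,H\}$ and any $I$ that
\begin{equation}\label{Am}
\frac{A^I_fm}m\le-\iint B^If_*\big(1-\cos^{2k}\hs\big)\dd\sigma\dd v_*+C .
\end{equation}
For $I=\sharp$, the $\sigma$-integral here is $|u|^\gamma(\lambda_k+O(\jp u^{2s-2}))$.

Next consider $\jp{Q^\sharp(g,H),mg}=\iiint B^\sharp g_*H\,(m'g'-mg)$. From $\jp{v'}\le\jp{v_*}\sin\hs+2\jp v$ we get
\[
\jp{v'}^k\le3\jp{v_*}^k\sin^k\hs+C_k\jp v^k .
\]
The loss term and the term with $C_k\jp v^k$ are $O(\|U\|_{L^2}^2)$, by Lemma~\ref{lem:far} with $l=0$. The remaining term is at most
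\[
\frac32\iiint BH\,(U_*^2+U'^2)\sin^k\hs\dd\sigma\dd v_*\dd v\le3\beta_k\int(H*|\cdot|^\gamma)\,U^2,\qquad\beta_k=\int b\sin^{k-4}\hs\dd\sigma .
\]
Here we used the singular change of variables $v_*\mapsto v'$, which produces the factor $\sin^{-3-\gamma}\hs$.

Apply \eqref{id1} to $Q^{[1/n,1]}(G,g)$ and $Q^\sharp(H,g)$, and drop the quadratic forms. With \eqref{S} and \eqref{Am} we obtain
\[
2\jp{\cL_ng,mg}\le\int U^2\Big[(c_0+6\beta_k-\lambda_k)\,H*|\cdot|^\gamma+C\jp v^{\gamma+2s-2}+C\Big]\dd v .
\]
Since $\beta_k\to0$, we can fix $k$ with $\lambda_k\ge c_0+6\beta_k+1$. Because $H\ge G/2$, we have $H*|\cdot|^\gamma\gtrsim\jp v^\gamma$ for large $|v|$. As $s<1$, the bracket is bounded above.
\end{proof}

\section{Linear Local Theory: The Adjoint Problem}\label{sec:adj}

Adjoints are taken for the unweighted $L^2$ pairing. Put $k'=k+14$.

\begin{prop}\label{prop:adj}
Let $\|\psi\|_{L^2(0,T;L^2_{-k})}\le1$. There is a solution $\vp$ of
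\begin{equation}\label{adj}
-\cT\vp=\cL^*\vp+\psi,\qquad\vp(T)=0,
\end{equation}
such that $\chi\vp\in C([0,T];L^2)$ for all $\chi\in C_c^\infty(\R^3)$, and
\begin{equation}\label{adjest}
\|\vp\|_{L^\infty(0,T;L^2_{-k})}\lesssim T^{1/2},\qquad
\|\vp\|_{L^2(\tau,2\tau;H^{2s}_{-k'})}\lesssim(T/\tau)^{1/2}\quad\text{for }0<\tau\le T/2 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Truncated problem.} For $g\in C_c^\infty((0,T]\times\T^3\times\R^3)$, Proposition~\ref{prop:weight} and Gronwall's inequality give
\[
\|g\|_{L^2(0,T;L^2_k)}\lesssim T^{1/2}\|(\cT-\cL_n)g\|_{L^1(0,T;L^2_k)}.
\]
Apply the Hahn--Banach theorem to the functional $(\cT-\cL_n)g\mapsto\int_0^T\jp{g,\psi}\dd t$. We obtain $\vp^n$, bounded by $CT^{1/2}$ in $L^\infty(0,T;L^2_{-k})$, that solves \eqref{adj} with $\cL_n$ in place of $\cL$. For each such $g$ we have $\cL_ng\to\cL g$ in $L^1(0,T;L^2_k)$, by \eqref{Kpt}, evenness of $K_G$ and the formula for $S^I$. Hence a weak-$*$ limit $\vp$ of a subsequence solves \eqref{adj} and satisfies the first bound.

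\smallskip
\emph{Step 2: Localization.} Fix $\tau$ and work on the time interval $(\tau,\tau')$, where $\tau'=\min(4\tau,T)$. Let $\ell=\ve\tau^{1/(2s)}$, with $\ve$ small and to be chosen, and let $n>1/\ell$.

Take a smooth partition of unity $\{\tilde\chi_j(y,v)\}$ on $\T^3\times\R^3$ with bounded overlap, such that $\tilde\chi_j$ is supported in $\{|y-y_j|\le\ell\tau,\ |v-v_j|\le\ell\}$ and $|\nabla_y^a\nabla_v^i\tilde\chi_j|\lesssim(\ell\tau)^{-a}\ell^{-i}$. Put $\chi_j=\tilde\chi_j(x-tv,v)$. Then $\cT\chi_j=0$ and $|\nabla_v^i\chi_j|\lesssim\ell^{-i}$. Let $\zeta(t)$ equal $1$ for $t\le2\tau$ and $0$ for $t\ge4\tau$, with $|\zeta'|\lesssim1/\tau$. The functions
\[
\vp_j=\zeta\chi_j\vp^n
\]
vanish at $t=\tau'$, and their sum is $\zeta\vp^n$.

Let $I=[1/n,\ell]$ and $A=A^I_G$. We compare $A$ with the Fourier multiplier $A_j=-p_j(t,D_v)$, where
\[
p_j(t,\eta)=\int G(t,y_j+tv_j,v_j-u)\,\Psi^I(u,\eta)\dd u .
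\]
Define
\[
|\eta|_j=\frac{|v_j\wedge\eta|+|\eta|}{\jp{v_j}},\qquad a_j(\eta)=\jp{v_j}^{\gamma+2s}\big(1+\min(n,|\eta|_j)\big)^{2s}.
\]
Since $|\eta|\le\jp{v_j}|\eta|_j$ and $\gamma>-3$,
\begin{equation}\label{iso}
(1+\min(n,|\eta|))^{2s}\le\jp{v_j}^3a_j(\eta).
\end{equation}

\smallskip
\emph{Step 3: The freezing error.} Put $v_*=v_j-u$ and $\Theta=2\jp{v_j}\jp{v_*}/|u|\ge1$. Both $|\hat u\wedge\eta|$ and $(|\eta|/|u|)^{1/2}$ are at most $\Theta(1+|\eta|_j)$. We also have $\int_{1/n}^1r^{-1-2s}\min(1,r^2z^2)\dd r\lesssim\min(n,z)^{2s}$. Thus \eqref{jump} and \eqref{E} give
\begin{equation}\label{aniso}
|\Psi^I(u,\eta)|\lesssim|u|^\gamma\jp{v_*}^{2s}\jp{v_j}^{-\gamma}a_j(\eta).
\end{equation}
On the support of $P_u^I\vp_j$ we have $|v-v_j|\le2\ell$ and $|x-y_j-tv_j|\le5\ell\tau$. By \eqref{mod}, on this support
\[
|G(t,x,v-u)-G(t,y_j+tv_j,v_j-u)|\le\omega(7\ve)\jp{v_*}^{-6}.
\]
Now use \eqref{super}, \eqref{aniso} and $\int|v_j-v_*|^\gamma\jp{v_*}^{2s-6}\dd v_*\lesssim\jp{v_j}^\gamma$. With $\|\cdot\|$ denoting the norm of $L^2((\tau,\tau')\times\T^3\times\R^3)$, we obtain
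\begin{equation}\label{freeze}
\|(A-A_j)\vp_j\|\lesssim\omega(7\ve)\,\|a_j(D_v)\vp_j\|.
\end{equation}
The constant is independent of $j$, $\tau$ and $\ve$.

\smallskip
\emph{Step 4: Ellipticity.} Choose $R\ge1$ such that $\int_{|v_*|>R}G_*\dd v_*\le D_0/4$. For $\eta\ne0$ and $0<\ve_1<1/4$, consider the set
\[
\big\{|v_*|\le R:\ |(v_j-v_*)\wedge\eta|\le\ve_1(|v_j\wedge\eta|+|\eta|)\big\}.
\]
It is empty if $|v_j\wedge\eta|\ge(2R+1)|\eta|$. Otherwise it lies within distance $\ve_1(2R+2)$ of a line. Since $G$ is bounded, we can fix $\ve_1=\ve_1(M,D_0)$ so that the complement of this set in $B_R$ carries mass at least $D_0/2$. On that complement,
\[
|u|\ge\ve_1,\qquad|u|\approx\jp{v_j},\qquad z:=|\hat u\wedge\eta|\gtrsim|\eta|_j .
\]
Require $\ve\le\ve_1/2$, so that $\ell\le|u|/\sqrt2$ there. If $z_n=\min(n,z)\ge2/\ell$, then \eqref{jump} and \eqref{E}, integrated over $1/z_n\le r\le2/z_n$, give $\operatorname{Re}\Psi^I\gtrsim|u|^{\gamma+2s}z_n^{2s}$. In all cases $\operatorname{Re}\Psi^I\ge0$. Hence
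\begin{equation}\label{ell}
\operatorname{Re}p_j+\nu_j\gtrsim a_j,\qquad\text{where }\nu_j=\jp{v_j}^{\gamma+2s}\ell^{-2s}.
\end{equation}

The equation for $\vp_j$ is $-\cT\vp_j+(p_j(t,D_v)+\nu_j)\vp_j=(A-A_j)\vp_j+g_j$, with
\[
g_j=\nu_j\vp_j-\zeta'\chi_j\vp^n+\zeta\chi_j\big(\psi+(\cL_n^*-A)\vp^n\big)+(\chi_jA-A\chi_j)(\zeta\vp^n).
\]
Apply Lemma~\ref{lem:max}, using \eqref{ell}. Then fix $\ve=\ve(M,D_0)$ so small that the term \eqref{freeze} can be absorbed. This is legitimate because $a_j$ is bounded for each $n$. We get
\begin{equation}\label{cell}
\|a_j(D_v)\vp_j\|\lesssim\|g_j\|.
\end{equation}
From now on $\ell^{-2s}\approx1/\tau$.

\smallskip
\emph{Step 5: Summation.} The commutator is
\[
(A\chi_j-\chi_jA)f=f\,A\chi_j+\int_{|h|\in I}K_G(v+h,h)\,\Delta_h\chi_j\,\Delta_hf\dd h .
\]
When $f=\zeta\vp^n=\sum_i\vp_i$, only a bounded number of neighbouring cells $i\sim j$ contribute, and $\jp{v_i}\approx\jp{v_j}$ for them. By \eqref{Pchi}, $|A\chi_j|\lesssim\jp v^3\ell^{-2s}$. For $|h|\ge1/n$ we have $|e^{ih\cdot\eta}-1|\lesssim|h|^s\min(n,|\eta|)^s$, so \eqref{iso} gives
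\[
\|\Delta_h\vp_i\|\lesssim|h|^s\jp{v_i}^{3/2}\|a_i(D_v)\vp_i\|^{1/2}\|\vp_i\|^{1/2}.
\]
Use \eqref{Kpt}, $|\Delta_h\chi_j|\lesssim|h|/\ell$ and $\ell^{-1}\int_{|h|\le\ell}|h|^{-2-s}\dd h\approx\ell^{-s}$. For every $\ve'>0$, Young's inequality yields
\[
\|(A\chi_j-\chi_jA)(\zeta\vp^n)\|\le\sum_{i\sim j}\Big(\ve'\|a_i(D_v)\vp_i\|+C_{\ve'}\jp{v_j}^{11}\tau^{-1}\|\vp_i\|\Big).
\]
The operator $\cL_n^*-A=A_G^{(\ell,1]}+(\cL^\sharp)^*$ maps $L^2_{-k}$ to $L^2_{-k-5}$ with norm $O(1/\tau)$, by \eqref{Kpt} and Lemma~\ref{lem:far}.

Square \eqref{cell}, multiply by $\jp{v_j}^{-2k-22}$ and sum over $j$. The left side is finite for each $n$, so the terms with $\ve'$ can be absorbed. This gives
\[
\sum_j\jp{v_j}^{-2k-22}\|a_j(D_v)\vp_j\|^2\lesssim\tau^{-2}\|\vp^n\|^2_{L^2(\tau,\tau';L^2_{-k})}+1\lesssim T/\tau .
\]
By \eqref{iso} and weak lower semicontinuity as $n\to\infty$,
\[
\sum_j\jp{v_j}^{-2k'}\|\zeta\chi_j\vp\|^2_{L^2(\tau,\tau';H^{2s})}\lesssim T/\tau .
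\]
For functions $f_j$ whose supports have bounded overlap, $\|\sum f_j\|^2_{H^{2s}}\lesssim\sum\|f_j\|^2_{H^{2s}}$. This is seen from the Gagliardo seminorm, applied to the gradient if $2s>1$. The second bound in \eqref{adjest} follows.

\smallskip
\emph{Step 6: Continuity at $t=0$.} Let $m=\chi^2$. By \eqref{adjest} and \eqref{Q2}, Lemma~\ref{lem:LM} applies to $\chi\vp$ on $(t_0,T)$ for every $t_0>0$. Together with \eqref{id2} it gives
\[
\|\chi\vp(t_0)\|_{L^2}^2+\int_{t_0}^T\!\!\iiint_{|h|\le1}K_G\,m(v+h)|\Delta_h\vp|^2
=\int_{t_0}^T\!\!\iint\Big(\vp^2Q^\flat(G,m)+2m\vp\big((\cL^\sharp)^*\vp+\psi\big)\Big).
\]
The function $Q^\flat(G,m)$ is bounded and has bounded support in $v$, so the right side is bounded independently of $t_0$. By Lemma~\ref{lem:coer}(b), $\chi\vp\in L^2((0,T)\times\T^3;H^s)$ for every $\chi$. By Lemma~\ref{lem:coer}(c), $\cT(\chi\vp)\in L^2((0,T)\times\T^3;H^{-s})$. Lemma~\ref{lem:LM} now applies on all of $[0,T]$.
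\end{proof}

\section{Nonlinear Local Theory}\label{sec:local}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem~\ref{main}(a)]
It suffices to prove $F=G$ on an interval $[0,T_1]$ whose length depends only on $M$ and $D_0$, since the argument can then be repeated. Let $w=F-G$, $T_1\le1$, and
\[
X=\sup_{0<\tau\le T_1}\tau^{-1/2}\|w\|_{L^2(0,\tau;L^2_k)}.
\]
This is finite because $w$ is bounded in $L^\infty_{q_0}$.

We have $\cT w=Q(G,w)+Q(w,F)$ and $w(0)=0$. By \eqref{Q1} and Lemma~\ref{lem:avg},
\[
\|w\|_{L^2(0,2\tau;H^{-1})}\lesssim\tau^{1/16}\,\tau^{1/2}X\qquad\text{for }2\tau\le T_1 .
\]
Insert this in \eqref{Q3}, with $\ve=\tau^{1/32}$ and $l=k'$. With $\kappa'=\kappa/64$, we obtain for any $\vp$
\begin{equation}\label{gain}
\int_\tau^{2\tau}|\jp{Q^\flat(w,F),\vp}|\dd t\lesssim\tau^{\kappa'}\,\tau^{1/2}X\,\|\vp\|_{L^2(\tau,2\tau;H^{2s}_{-k'})}.
\end{equation}

Fix $T\le T_1$ and $\psi$ with $\|\psi\|_{L^2(0,T;L^2_{-k})}\le1$, and let $\vp$ be given by Proposition~\ref{prop:adj}. For $t_0>0$ we may use $\vp$ as a test function in \eqref{weq} on $[t_0,T]$. To justify this, cut off in $v$ and mollify in $x$; both operations commute with $\cT$. Then mollify in $(t,v)$. The approximations converge to $\vp$ in $L^2(t_0,T;H^{2s}_{-k'})$, and their images under $\cT$ converge in $L^2(t_0,T;L^2_{-k'-6})$. All terms pass to the limit by Lemmas~\ref{lem:Q} and~\ref{lem:far}, since $q_0\ge k'+8$. Thus
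\[
\int_{t_0}^T\jp{w,\psi}\dd t=\jp{w(t_0),\vp(t_0)}+\int_{t_0}^T\jp{Q^\flat(w,F),\vp}\dd t .
\]
As $t_0\to0$, we have $w(t_0)\rightharpoonup0$, while $\vp(t_0)$ converges strongly in $L^2$ on bounded sets of velocities. Large velocities contribute uniformly little to the pairing. Hence the boundary term tends to zero.

Sum \eqref{gain} over $\tau=2^{-i}T$, $i\ge1$, and use \eqref{adjest}:
\[
\Big|\int_0^T\jp{w,\psi}\dd t\Big|\lesssim X\sum_\tau\tau^{\kappa'}\tau^{1/2}(T/\tau)^{1/2}\lesssim T^{1/2}\,T_1^{\kappa'}X .
\]
Taking the supremum over $\psi$ and $T$ gives $X\le CT_1^{\kappa'}X$. Therefore $X=0$ if $T_1$ is small.
\end{proof}

\subsection{Existence}
We approximate the kernel by $B_n=\Phi(|u|)\,b\,\one_{\theta\ge1/n}$, where $\Phi(\rho)=\min(\rho,n)^\gamma$ if $\gamma>0$ and $\Phi(\rho)=\rho^\gamma$ if $\gamma\le0$. Denote the corresponding objects by $Q_n,K^n,L^n,S_n$. The representation formulas of Section~\ref{sec:tools} hold with $\Phi(\rho)$ in place of $\rho^\gamma$. So do \eqref{Pchi}, \eqref{Q1}, \eqref{Kpt} and \eqref{id1}, uniformly in $n$. Moreover $0\le S_n\le c_0\Phi$.

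\begin{lem}\label{lem:barrier}
Let $q_0$ be large enough, $q\ge q_0$ and $g=\jp v^{-q}$. If $0\le f\le Ng$ and $n$ is large, then
\[
Q_n(f,f)\le\nu\,(Ng-f)+C_qN^2g,\qquad\text{where }\nu(v)=\int K^n_f(v,h)\dd h .
\]
\end{lem}

\begin{proof}
Write $Q_n(f,f)=\nu(Ng-f)+\mathcal I+(f*S_n)f$, where $\mathcal I=\int K^n_f(v,h)\,(f(v+h)-Ng(v))\dd h$. If $|v|\le100$, then $\mathcal I\le NL^n_fg\lesssim N^2$ by \eqref{Kpt} and evenness, and the claim follows. Let $|v|>100$ and $\rho=\int f$. Then
\[
(f*S_n)f\le Ng\,\big(c_0\rho\,\Phi(|v|)+CN\big).
\]
With $D=\{h:|v+h|\le|v|/10\}$, we have
\[
\mathcal I\le N\int_{D^c}K^n_f\,\Delta_hg\dd h+\int_DK^n_f\,f(v+h)\dd h=:\mathcal I_1+\mathcal I_2 .
\]

For $\mathcal I_1$ use \eqref{Ly} and put $z=v+y$. Suppose first that $|z|\le|v|/100$. Since $v\cdot h=z\cdot h$,
\[
\frac{\jp{v+h}^2}{\jp v^2}=\cos^{-2}\hs+Z,\qquad Z=\Big(\frac{|y|^2}{\jp v^2}-1\Big)\tan^2\hs+\frac{2z\cdot h}{\jp v^2}.
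\]
Here $|Z|\le1/10$, so $h\notin D$. Also $|Z|\lesssim\theta\jp z/|v|$ and $|\int Z\dd e|\lesssim\theta^2\jp z/|v|$. The mean of $g(v+h)/g(v)$ over $e$ is therefore $\cos^q\hs+O(\theta^2\jp z/|v|)$. We have $\cos^{-3}\hs\;\Phi(|y|/\cos\hs)\ge\Phi(|y|)\ge\Phi(|v|)-C|z|$. As $\gamma\le1$, for large $n$ the inner integral in \eqref{Ly} is at most
\[
g(v)\big(-(\lambda_{q_0/2}-1)\Phi(|v|)+C_q\jp z\big).
\]
If $|z|>|v|/100$, the inner integral over $h\notin D$ is at most $C_q|y|^{\gamma+2s}g(v)$. This follows from Taylor's formula for $|h|\le1$, and from $g(v+h)\le10^qg(v)$ for $|h|>1$. The decay of $f$ now gives
\[
\mathcal I_1\le Ng\,\big(-(\lambda_{q_0/2}-1)\rho\,\Phi(|v|)+C_qN\big).
\]

For $\mathcal I_2$ put $z=v+h$, so that $|z|\le|v|/10$. In the integral defining $K^n_f(v,h)$ we have $|y|\ge|h|\ge0.9|v|$, and hence
\[
|v+y|^2=|v|^2+2z\cdot y+|y|^2\ge|v|^2+\tfrac79|y|^2,\qquad
\frac{4B_n}{|h||u|}\le C\,\frac{\Phi(|v|)}{|v|^2}\Big(\frac{|y|}{|v|}\Big)^4,
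\]
with $C$ independent of $q$. Thus $\mathcal I_2\le\beta'_{q_0}Ng\rho\,\Phi(|v|)$, where
\[
\beta'_q=C\int_{Y\in\R^2,\ |Y|\ge0.9}|Y|^4\big(1+|Y|^2/2\big)^{-q/2}\dd Y\to0\qquad\text{as }q\to\infty .
\]
It remains to choose $q_0\ge2k+10$ with $\lambda_{q_0/2}\ge1+c_0+\beta'_{q_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
\emph{Approximate solutions.} For fixed $n$ and $0\le f\le2Mg$, both $\nu$ and the loss rate $\iint B_nf_*\dd\sigma\dd v_*$ are bounded by a constant $\Lambda_n$. Lemma~\ref{lem:barrier} with $f=g$ then shows that the gain term of $Q_n(g,g)$ is $O_n(g)$. Hence $Q_n$ is a bounded bilinear map on $L^\infty_q$.

Let $N(t)=M/(1-C_qMt)$ and $T\le1/(2C_qM)$. Define $F\mapsto\tilde F$ by
\[
(\cT+\Lambda_n)\tilde F=Q_n(F,F)+\Lambda_nF,\qquad\tilde F(0)=F_0 .
\]
If $0\le F\le N(t)g$, then by Lemma~\ref{lem:barrier} the right side lies between $0$ and $(\cT+\Lambda_n)(Ng)$. So the map preserves this set of functions. It is a contraction there for the norm $\sup_te^{-\lambda t}\|F(t)\|_{L^\infty_q}$ with $\lambda$ large. Its fixed point $F^n$ solves $\cT F^n=Q_n(F^n,F^n)$, and $0\le F^n\le2Mg$.

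\emph{Lower bound.} Given $x_0$, let $v_0$ be as in the definition of $\cK_q(M,\delta)$. Then $|v_0|$ is bounded in terms of $M$ and $\delta$. Take $0\le\chi\le1$, smooth, supported in $B_\delta(x_0)\times B_\delta(v_0)$ and equal to $1$ on the product of the balls of half the radius. By \eqref{Kpt} and evenness, $L^n_{F^n}[\chi(x-tv,v)]\ge-C_1$ for $v\in B_\delta(v_0)$. For other $v$ this quantity is non-negative. So $f=\delta(\chi(x-tv,v)-C_1t)$ satisfies $\cT f\le L^n_{F^n}f$, whereas $\cT F^n\ge L^n_{F^n}F^n$. The kernel $K^n$ is non-negative with bounded integral, so Gronwall's inequality for $\sup(f-F^n)_+$ gives $F^n\ge f$. After decreasing $T$, we get $F^n\ge\delta/2$ on $[0,T]\times B_{\delta/4}(x_0)\times B_{\delta/2}(v_0)$. Hence $\int F^n\dd v\ge D_0=c\delta^4$ a.e.

\emph{Passage to the limit.} By \eqref{Q1}, $\cT F^n$ is bounded in $L^2_{t,x}H^{-2s}_v$. By the averaging lemma \cite{DLM}, the averages $\int F^n\vartheta\dd v$ are precompact in $L^2_{t,x}$ for each $\vartheta\in C_c^\infty(\R^3)$. Along a subsequence, we therefore have $F^n(t,x,\cdot)\rightharpoonup F(t,x,\cdot)$ weak-$*$ in $L^\infty_q$ for a.e.\ $(t,x)$. At these points also $F^n(v)F^n(v_*)\rightharpoonup F(v)F(v_*)$. By \eqref{Pchi} and dominated convergence, $F$ is a weak solution. It satisfies $F\le2Mg$ and $\int F\dd v\ge D_0$.

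Let $m=\chi^2$ with $\chi\in C_c^\infty(\R^3)$. Multiplying the equation by $mF^n$ and using \eqref{id1} gives
\[
\int_0^T\!\!\int_{\T^3}\iiint B_nF^n_*\,m'\,\big((F^n)'-F^n\big)^2\le C_\chi .
\]
Restrict to $\theta\ge\theta_0>0$ and use
\[
\big((F^n)'-F^n\big)^2\ge2\big((F^n)'-F^n\big)(F'-F)-(F'-F)^2 .
\]
The resulting terms are linear in $F^n_*F^n$, in $F^n_*(F^n)'$ or in $F^n_*$. They converge, after the regular change of variables in the second case. Letting $\theta_0\to0$, we get $\int_0^T\iiint K_F\,m\,|\Delta_hF|^2\le C_\chi$. By Lemma~\ref{lem:coer}(b), $F$ is regular. Its uniqueness follows from part (a).
\end{proof}

\subsection{Continuous dependence}
\begin{proof}[Proof of Theorem~\ref{main}(c)]
We may assume that the time $T$ in (b) is at most $1$. The solutions $F^n$ with data $F^n_0$ are regular, with the same $D_0$ and the same upper bound $2M\jp v^{-q}$. By Proposition~\ref{prop:mod}, every subsequence has a further subsequence converging locally uniformly in $(0,T]\times\T^3\times\R^3$. By the upper bound, it converges in $L^\infty_{q'}$ uniformly for $t\ge t_0$. By dominated convergence, the limit is a weak solution with datum $F_0$. It equals $F$ by part (a), so the whole sequence converges.
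\end{proof}

\section{Nonlinear Global Theory}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{global}]
(a) Let $G$ be the solution in Theorem A. If $\delta_0$ is small, then $G(t)$ lies in a fixed class $\cK_{q_0}(M',\delta')$ for all $t\ge0$. Let $F$ be another weak solution with the same datum. If $F(t_1)=G(t_1)$, then by Theorem~\ref{main}(b) both coincide with the regular solution on $[t_1,t_1+T]$, where $T$ does not depend on $t_1$. Hence $F=G$ for all times.

(b) Let $q=k_1+2$. After increasing $M$ and decreasing $\delta$, we may assume that $\mu\in\cK_q(M,\delta)$. Let $T$ be given by Theorem~\ref{main}(b). The solution with datum $\mu$ is $\mu$ itself. Convergence in $H^{-1}$ implies convergence in distributions, so Theorem~\ref{main}(c), with $q'=k_0+2$, provides $\ve>0$ such that
\[
F_0\in\cK_q(M,\delta),\quad\|F_0-\mu\|_{H^{-1}}\le\ve\qquad\Longrightarrow\qquad\|F(T)-\mu\|_{L^2_{k_0}\cap L^\infty_{k_0}}\le\delta_* .
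\]
Moreover $0\le F(T)\le2M\jp v^{-q}$, so $F(T)\in L^2_{k_1}$. This decay also allows $1$, $v$ and $|v|^2$ as test functions, so $F(T)$ is normalized. Theorem A with datum $F(T)$ continues the solution to all times, with exponential decay. Uniqueness holds on $[0,T]$ by Theorem~\ref{main}(b), and on $[T,\infty)$ by part (a).
\end{proof}

\end{document}
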